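\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Galois orbits and non-vanishing]{Galois Orbits and Density-One Non-vanishing of Twisted Central $L$-values in the Level Aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We combine Petersson's formula with Galois conjugation to reach the optimal proportion of non-vanishing in families of modular $L$-functions of fixed weight and growing level. For example, let $p$ be a large prime. For almost all fundamental discriminants $d$ of a given size between $p^{1+\eta}$ and $p^{3/2-\eta}$, almost all newforms $f$ of level $p^2$ for which $f\otimes\chi_d$ has root number $1$ satisfy $L(1/2,f\otimes\chi_d)\neq0$. In weight $2$, almost all of the remaining twists have a simple central zero. The results are unconditional and save a power of the level.
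\end{abstract}
\maketitle

\section{Introduction}

A Fourier trace formula computes averages over a space of newforms. Applied to the first two mollified moments, it shows that many central $L$-values are non-zero. In this way Iwaniec and Sarnak \cite{IS} obtained the proportion $1/4$ for newforms of fixed weight and large square-free level. Pi, Wang and Zhang \cite{PWZ} obtained the same proportion, with harmonic weights, for cubic level. Half of the forms have root number $-1$, so the proportion is at most $1/2$, and $1/2$ is expected to be the truth (see \cite{Br,IS}). Under the generalized Riemann hypothesis, the one-level density of \cite{ILS} gives $9/32$.

A moment does not distinguish a value which is zero from one which is small. The forms whose central value is zero, however, make up a union of Galois orbits, and these orbits are large when the level has a large square factor. We use this to prove the proportion $1/2$ for almost all quadratic twists of the family, with discriminants smaller than the level.

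Fix an integer $k\geq1$. Let $\cA(2k,q)$ be the set of normalized newforms of weight $2k$, level $q$ and trivial nebentypus. Write $\deg f$ for the degree of the Hecke field $\Q(f)$ and $\epsilon(f)$ for the root number. Let $\cD(X)$ be the set of fundamental discriminants $d$ with $X<|d|\leq2X$ and $(d,q)=1$, and let $\chi_d$ be the associated character. We call a pair $(f,d)$ \emph{exceptional} in either of two cases:
\begin{itemize}
\item type $0$: $\epsilon(f\otimes\chi_d)=1$ and $L(1/2,f\otimes\chi_d)=0$;
\item type $1$: $k=1$, $\epsilon(f\otimes\chi_d)=-1$ and $L'(1/2,f\otimes\chi_d)=0$.
\end{itemize}

\begin{thm}\label{thm-main}
Let $\eta>0$, let $q$ be any positive integer, and let $R,X\geq1$ satisfy
\begin{equation}\label{window}
\frac{q^{1+\eta}}{R}\leq X\leq (qR)^{1/2}q^{-\eta}.
\end{equation}
Then the number of exceptional pairs $(f,d)\in\cA(2k,q)\times\cD(X)$ with $\deg f\geq R$ is
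\[
O_{k,\eta}\big(q^{1-\eta/100}X\big).
\]
\end{thm}

There are $q^{1+o(1)}X$ pairs in all. The range \eqref{window} contains $X=q^{2/3}$ as soon as $R\geq q^{1/3+2\eta}$.

For many levels, ramification forces almost all Hecke fields to be this large. Let $q_*$ be the largest integer whose square divides $q$. Let $E$ be the set of primes $p\geq5$ for which $v_p(q)$ is even and positive. Put
\begin{equation}\label{def-rho}
\gamma(q)=\frac{q\prod_{p\in E}(p^2-1)}{\lcm\big(q,(p^2-1)_{p\in E}\big)},
\qquad \rho(q)=\frac{q_*}{\gamma(q)}.
\end{equation}
We have $\gamma(q)=1$ if $q$ is a prime power or if $E$ is empty.

\begin{thm}\label{thm-half}
Let $\eta>0$ and $\delta=\eta/500$. Suppose that
\begin{equation}\label{window-rho}
\frac{q^{1+\eta}}{\rho(q)}\leq X\leq (q\rho(q))^{1/2}q^{-\eta}.
\end{equation}
Then for all $d\in\cD(X)$ outside a proportion $O(q^{-\delta})$, the pair $(f,d)$ is exceptional for at most $q^{-\delta}|\cA(2k,q)|$ forms $f$, and
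\[
\sum_{\substack{f\in\cA(2k,q)\\ L(1/2,f\otimes\chi_d)\neq0}}1
=\Big(\frac12+O(q^{-\delta})\Big)\sum_{f\in\cA(2k,q)}1.
\]
The implied constants depend only on $k$ and $\eta$. In particular, these conclusions hold with some $\delta=\delta(\eta)>0$ in each of the following cases.
\begin{itemize}
\item[(a)] $q=p^2$ with $p$ prime, and $p^{1+\eta}\leq X\leq p^{3/2-\eta}$.
\item[(b)] $q=N^2$ with $N$ in a set of density one, and $N^{1+\eta}\leq X\leq N^{3/2-\eta}$.
\item[(c)] $q=p^n$ with $n\geq4$, or $q=N^n$ with $N$ square-free and $n\geq5$ odd, and $q^{3/5+\eta}\leq X\leq q^{7/10-\eta}$.
\item[(d)] $q=N^3M^5$ with $NM$ square-free and $M\geq N^\eta$, and $X=q^{2/3}$.
\end{itemize}
\end{thm}

There is no average over the level or the weight in Theorem \ref{thm-half}. In its range one has $|d|>q^{1/2}$, where we are not aware of an earlier result giving even a positive proportion.

Density-one theorems have recently appeared in two other aspects. For level one, Jin \cite{Jin} proves that every eigenform with root number $1$ has non-zero central value, and Xue \cite{Xue} obtains proportion one for quadratic twists as the weight grows. For a fixed elliptic curve, Goldfeld's conjecture has been announced by OpenAI \cite{OAI}; see also Smith \cite{Sm} and Burungale--Tian \cite{BT}. Those arguments are $2$-adic and keep the level of the untwisted forms fixed. Here that level exceeds the discriminant.

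In weight $2$ the theorem also covers the first derivative, for which mollification gives $7/8$ of the odd forms of prime level \cite{KMV}. This has the following arithmetic consequence.

\begin{thm}\label{thm-bsd}
Let $k=1$, and let $q$, $X$, $\delta$ be as in Theorem \ref{thm-half}. Let $J$ be the new part of $J_0(q)$. For all $d\in\cD(X)$ outside a proportion $O(q^{-\delta})$, the quadratic twist $J^{(d)}$ satisfies
\[
\ord_{s=1}L(s,J^{(d)})=\Big(\frac12+O(q^{-\delta}\log q)\Big)\dim J.
\]
Moreover, it has an isogeny factor $A$ over $\Q$ of dimension at least $(1-q^{-\delta})\dim J$, with finite Tate--Shafarevich group, such that
\[
\rank A(\Q)=\ord_{s=1}L(s,A)=\Big(\frac12+O(q^{-\delta})\Big)\dim J.
\]
\end{thm}

\begin{remark}
The method has two limits. First, it needs the average over $d$, so it does not prove the proportion $1/2$ for the untwisted family. Second, the levels $N^3$ of \cite{PWZ} have $\rho(q)=q^{1/3}$ and lie exactly on its boundary. Theorem \ref{thm-half} does not cover them, although case (d) covers them after multiplication by a factor as small as $N^{5\eta}$.
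\end{remark}

Averaging over Galois conjugates goes back to Rohrlich \cite{Ro}, and Chinta \cite{Ch} combined it with a mollifier. In their work one conjugates the twisting character, so the average can be computed. We conjugate the newform, and no formula is available for a sum over its orbit. Instead we regard the mollified central values as a matrix with rows indexed by $f$ and columns indexed by $d$. After the short terms are removed, Petersson's formula shows that the columns are nearly orthogonal. It follows that very few pairs of rows are correlated. Hence for \emph{any} partition of the rows into blocks of size at least $R$, almost all block averages are close to $1$. An exceptional pair would make the average over its Galois orbit equal to $0$.

Section \ref{sec-prelim} collects the results that we quote. In Section \ref{sec-trace} we apply the trace formula to a pair of quadratic twists. Section \ref{sec-nonvanishing} constructs the mollifier and proves Theorem \ref{thm-main}. In Section \ref{sec-degree} we bound the degrees of Hecke fields from below and deduce Theorems \ref{thm-half} and \ref{thm-bsd}. An elementary estimate needed for case (b) is given in Appendix \ref{appendix}.

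\section{Notation and Preliminaries}\label{sec-prelim}

We write $\cA=\cA(2k,q)$ and $\cD=\cD(X)$. The symbol $\ve$ denotes an arbitrarily small positive number, which may change from line to line. Implied constants may depend on $k$, $\eta$ and $\ve$, and $q$ is large in terms of these. The functions $\tau$, $\mu$, $\Lambda$ are the divisor, M\"obius and von Mangoldt functions. In Sections \ref{sec-prelim} and \ref{sec-trace} we assume $1\leq X\leq q$.

\subsection{Newforms and their twists}
Write $f(z)=\sum_n\lambda_f(n)n^{k-1/2}e(nz)$. For $f\in\cA$ we have Deligne's bound $|\lambda_f(n)|\leq\tau(n)$ and the relation
\begin{equation}\label{hecke}
\lambda_f(m)\lambda_f(l)=\sum_{\substack{e\mid(m,l)\\(e,q)=1}}\lambda_f(ml/e^2).
\end{equation}
The dimension formulas of \cite{GM} and \cite{Ma2} give
\begin{equation}\label{dimension}
q^{1-\ve}\ll|\cA|\ll q,\qquad \sum_{f\in\cA}\epsilon(f)\ll q^{1/2+\ve}.
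\end{equation}
For $d\in\cD$, the twist $f\otimes\chi_d$ is a newform of level $qd^2$ and trivial nebentypus. Its root number is $\epsilon(f)\chi_d(-q)$.

\subsection{Galois conjugation}
The group $\mathrm{Aut}(\mathbb C)$ acts on $\cA$, and the orbit of $f$ has $\deg f$ elements.

\begin{lemma}\label{lemma-galois}
If $(f,d)$ is exceptional of type $j$, then so is $(f^\sigma,d)$ for every $\sigma\in\mathrm{Aut}(\mathbb C)$.
\end{lemma}

\begin{proof}
We have $(f\otimes\chi_d)^\sigma=f^\sigma\otimes\chi_d$. Conjugate newforms with trivial nebentypus have the same root number, since the Fricke involution is defined over $\Q$. By Shimura \cite{Sh}, the central value of a newform vanishes if and only if that of each conjugate does. By Gross and Zagier \cite[Chapter V, Corollary 1.3]{GZ}, a newform of weight $2$ with trivial nebentypus has a simple central zero if and only if each conjugate does.
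\end{proof}

\subsection{Petersson's formula and two large sieves}
Extend $\cA$ to an orthogonal basis $\mathcal B$ of $S_{2k}(\Gamma_0(q))$, and put
$\omega_g=\Gamma(2k-1)(4\pi)^{1-2k}\langle g,g\rangle^{-1}$. For all $m,n\geq1$ one has \cite[Chapter 14]{IK}
\begin{equation}\label{petersson}
\sum_{g\in\mathcal B}\omega_g\lambda_g(m)\overline{\lambda_g(n)}
=\mathbf 1_{m=n}+2\pi(-1)^k\sum_{q\mid c}\frac{S(m,n;c)}{c}J_{2k-1}\Big(\frac{4\pi\sqrt{mn}}{c}\Big).
\end{equation}
For $f\in\cA$, the Rankin--Selberg method gives $\omega_f\gg q^{-1-\ve}$. The large sieve of Deshouillers and Iwaniec \cite[Theorem 2]{DI} therefore yields
\begin{equation}\label{sieve-f}
\sum_{f\in\cA}\Big|\sum_{n\leq T}a_n\lambda_f(n)\Big|^2\ll(qT)^\ve(q+T)\sum_{n\leq T}|a_n|^2
\end{equation}
for arbitrary complex $a_n$. We also use Heath-Brown's quadratic large sieve \cite[Corollary 2]{HB},
\begin{equation}\label{sieve-d}
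\sum_{d\in\cD}\Big|\sum_{n\leq T}a_n\chi_d(n)\Big|^2\ll(XT)^\ve(X+T)\sum_{\substack{n_1,n_2\leq T\\ n_1n_2=\square}}|a_{n_1}a_{n_2}|.
\end{equation}

\subsection{The approximate functional equation}
Fix $j\in\{0,1\}$. Let
\[
Q_d=\frac{|d|\sqrt q}{2\pi},\qquad
\mathcal L_d=\log Q_d+\frac{\Gamma'(k)}{\Gamma(k)},\qquad
\kappa_d=\frac{j}{\mathcal L_d}.
\]
For real $l\geq1$ and any $\sigma>0$, define
\begin{equation}\label{def-v}
v_d(l)=\frac{\mathcal L_d^{-j}}{2\pi i}\int_{(\sigma)}\frac{\Gamma(k+s)}{\Gamma(k)}\Big(\frac{Q_d}{l}\Big)^s\frac{ds}{s^{j+1}}.
\end{equation}
Moving the contour to $\Re s=-1/2$ or far to the right, we obtain
\begin{equation}\label{v-bounds}
v_d(l)=1-\kappa_d\log l+O\big((l/Q_d)^{1/2}\big),\qquad
l^av_d^{(a)}(l)\ll_{a,A}(1+l/Q_d)^{-A}.
\end{equation}
Put
\[
S(f,d)=\sum_{l\geq1}\frac{\lambda_f(l)\chi_d(l)}{\sqrt l}v_d(l).
\]

\begin{lemma}\label{lemma-afe}
If $(f,d)$ is exceptional of type $j$, then $S(f,d)=0$.
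\end{lemma}

\begin{proof}
The entire function $\Phi(s)=Q_d^s\Gamma(k+s)\Gamma(k)^{-1}L(1/2+s,f\otimes\chi_d)$ satisfies $\Phi(-s)=(-1)^j\Phi(s)$. Integrate $\Phi(s)s^{-j-1}$ over $\Re s=1$ and move the contour to $\Re s=-1$. This gives $2\mathcal L_d^jS(f,d)=\Phi^{(j)}(0)=0$.
\end{proof}

\subsection{Separation of variables}\label{subsec-split}
Our coefficients will depend mildly on $d$. For a function $\alpha(n,d)$ on the finite set $\{n\leq q^2\}\times\cD$, let
\[
[\alpha]=\inf\Big\{\sum_i\|a_i\|_\infty\|b_i\|_\infty:\ \alpha(n,d)=\sum_ia_i(n)b_i(d)\Big\}.
\]
This is a norm, and it dominates the supremum norm. We use two immediate properties.
\begin{itemize}
\item A seminorm which is at most $C$ on all products $a(n)b(d)$ with $|a|,|b|\leq1$ is at most $C[\alpha]$ at $\alpha$.
\item If a linear operator of $\ell^\infty$-norm $C$ is applied in the variable $n$, and the result is multiplied by a function of $d$ bounded by $1$, then $[\alpha]$ is multiplied by at most $C$. The analogous statement holds for bilinear operators.
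\end{itemize}
Taking $\sigma=1/\log q$ in \eqref{def-v} shows that $(l,d)\mapsto v_d(l)$ satisfies
\begin{equation}\label{v-split}
[v]\ll\log q.
\end{equation}

\section{The trace formula for a pair of quadratic twists}\label{sec-trace}

The next proposition bounds the off-diagonal terms uniformly in the two discriminants. For complete central values and prime level there are exact formulas of a similar shape, due to Michel and Ramakrishnan \cite{MR}, which come from the work of Gross and Zagier.

\begin{prop}\label{prop-pair}
Let $d_1,d_2\in\cD$ and $1\leq T_1,T_2\leq q^2$, and put $T=\sqrt{T_1T_2}$. For $i=1,2$, let $W_i$ be a smooth real function supported in $[T_i,4T_i]$ with $W_i^{(a)}\ll_aT_i^{-a}$. Put
$P_i(g)=\sum_n\lambda_g(n)\chi_{d_i}(n)W_i(n)n^{-1/2}$. Then
\[
\sum_{g\in\mathcal B}\omega_gP_1(g)\overline{P_2(g)}
=\sum_n\frac{\chi_{d_1}(n)\chi_{d_2}(n)W_1(n)W_2(n)}{n}
+O\Big(q^\ve\Big(\frac Xq+\frac{T}{qX}\Big)\Big).
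\]
\end{prop}

\begin{proof}
The diagonal in \eqref{petersson} gives the main term. The remainder is $2\pi(-1)^k\sum_{q\mid c}\Sigma(c)/c$, where
\begin{gather*}
\Sigma(c)=\sum_{m,n}\chi_{d_1}(m)\chi_{d_2}(n)S(m,n;c)F(m,n),\\
F(x,y)=\frac{W_1(x)W_2(y)}{\sqrt{xy}}J_{2k-1}\Big(\frac{4\pi\sqrt{xy}}{c}\Big).
\end{gather*}
By Weil's bound and $J_{2k-1}(z)\ll z$, the terms with $c>q^{20}$ contribute $O(q^{-2})$. Assume now that $c\leq q^{20}$.

\emph{Poisson summation.} Put $D_i=|d_i|$ and $\widehat F(\xi_1,\xi_2)=\iint F(x,y)e(x\xi_1+y\xi_2)\,dx\,dy$. Open the Kloosterman sum and expand each primitive character $\chi_{d_i}$ in additive characters. Poisson summation then gives
\begin{equation}\label{poisson}
|\Sigma(c)|\leq\frac1{\sqrt{D_1D_2}}\sideset{}{^*}\sum_{h\bmod c}\ \sum_{\substack{a_1,a_2\in\Z\\(a_i,D_i)=1}}
\Big|\widehat F\Big(\frac{u_1}{cD_1},\frac{u_2}{cD_2}\Big)\Big|,
\end{equation}
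where $u_1=a_1c+hD_1$, $u_2=a_2c+\bar hD_2$ and $h\bar h\equiv1\pmod c$.

If $u_1=0$, then the reduced fractions $a_1/D_1$ and $-h/c$ are equal, so $c=D_1$. This is impossible, because $q\mid c$ and $(q,D_1)=1$. The same applies to $u_2$. Thus
\begin{equation}\label{congruence}
u_1u_2\neq0,\qquad u_1u_2\equiv D_1D_2\pmod c.
\end{equation}
Also $u_1$ determines $h$ modulo $c/(c,D_1)$. Hence each pair $(u_1,u_2)$ occurs at most $(c,D_1)$ times in \eqref{poisson}.

\emph{The integral.} We claim that, uniformly in $\xi_1$ and $\xi_2$,
\begin{equation}\label{F-size}
\widehat F(\xi_1,\xi_2)\ll\frac{cT^2}{(c+T)^2}.
\end{equation}
For $c\geq T$ this follows from $J_{2k-1}(z)\ll z$. For $c<T$, write
\[
J_{2k-1}(z)=z^{-1/2}\big(e^{iz}\Omega(z)+e^{-iz}\overline{\Omega(z)}\big),\qquad z^a\Omega^{(a)}(z)\ll_a1\quad(z\geq1).
\]
For fixed $y$, the phase $\pm4\pi\sqrt{xy}/c+2\pi x\xi_1$ has second derivative of size $T/(cT_1^2)$ in $x$. The amplitude has supremum and total variation $O(T^{-1}(c/T)^{1/2})$. By the second derivative test, the integral over $x$ is $O(cT_1/T^2)$. Integration over $y$ gives $O(c)$, which proves \eqref{F-size}.

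Next, $x^ay^b\partial_x^a\partial_y^bF\ll_{a,b}T^{-1}(1+T/c)^{a+b}$. Repeated integration by parts shows that, with a negligible error, we may restrict \eqref{poisson} to $|u_i|\leq q^\ve D_i(c+T)/T_i$ for $i=1,2$. Then $|u_1u_2|\ll q^\ve X^2(c+T)^2/T^2$. By \eqref{congruence} and the divisor bound, the number of remaining pairs $(u_1,u_2)$ is
\[
\ll q^\ve\Big(1+\frac{X^2(c+T)^2}{cT^2}\Big).
\]

\emph{The sum over $c$.} These estimates give
\[
\frac{\Sigma(c)}{c}\ll q^\ve(c,D_1)\Big(\frac{T^2}{X(c+T)^2}+\frac Xc\Big)
\leq q^\ve\frac{(c,D_1)}{c}\Big(\frac TX+X\Big).
\]
Since $(q,D_1)=1$, the sum of $(c,D_1)/c$ over multiples $c\leq q^{20}$ of $q$ is $O(q^{-1+\ve})$. The proposition follows.
\end{proof}

We apply this to the long part of $S(f,d)$. Fix a smooth function $U$ with $0\leq U\leq1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $1\leq Y\leq X$, and let $Y'$ be the least number of the form $2^iY$ which exceeds $Xq^{3/5}$. Put $U^\sharp(l)=U(l/Y')-U(l/Y)$. For $g\in\mathcal B$ define
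\[
S^\flat(g,d)=\sum_l\frac{\lambda_g(l)\chi_d(l)}{\sqrt l}v_d(l)U(l/Y),\qquad
S^\sharp(g,d)=\sum_l\frac{\lambda_g(l)\chi_d(l)}{\sqrt l}v_d(l)U^\sharp(l).
\]
For $f\in\cA$, the decay in \eqref{v-bounds} gives
\begin{equation}\label{split-S}
S(f,d)=S^\flat(f,d)+S^\sharp(f,d)+O(q^{-10}).
\end{equation}

\begin{prop}\label{prop-gram}
Let $G(d_1,d_2)=\sum_{g\in\mathcal B}\omega_gS^\sharp(g,d_1)\overline{S^\sharp(g,d_2)}$. Then
\[
\frac1{X^2}\sum_{d_1,d_2\in\cD}|G(d_1,d_2)|^2\ll q^\ve\Big(\frac1Y+\frac{X^2}{q^2}+q^{-4/5}\Big).
\]
\end{prop}

\begin{proof}
The function $U^\sharp(l)$ is a sum of $O(\log q)$ functions $U(l/(2T))-U(l/T)$ with $Y\leq T\leq Xq^{3/5}$. By \eqref{v-bounds} and Proposition \ref{prop-pair},
\[
G(d_1,d_2)=\sum_l\frac{\chi_{d_1}(l)\chi_{d_2}(l)v_{d_1}(l)v_{d_2}(l)U^\sharp(l)^2}{l}
+O\Big(q^\ve\Big(\frac Xq+q^{-2/5}\Big)\Big).
\]
Fix $d_2$ and consider the terms with $T<l\leq2T$, where $T\geq Y$. We separate $d_1$ from $l$ by \eqref{v-split} and apply \eqref{sieve-d}. There are $O(T^{1+\ve})$ pairs $l_1,l_2\leq2T$ whose product is a square. So the sum over $d_1$ of the squared absolute value of this piece is
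\[
\ll q^\ve\frac{X+T}{T}\ll q^\ve\frac XY.
\]
Summing over the dyadic pieces and over $d_2$ completes the proof.
\end{proof}

\section{Non-vanishing of twisted $L$-values}\label{sec-nonvanishing}

In this section we prove Theorem \ref{thm-main}. We may assume that some form has degree at least $R$, so that $R\ll q$. For large $q$, the hypothesis \eqref{window} then implies
\begin{equation}\label{sizes}
R\geq q^{1/3+4\eta/3},\qquad \eta\leq\tfrac12,\qquad q^\eta\ll X\leq q.
\end{equation}
We choose
\[
Z=q^{\eta/4},\qquad Y=\frac{X}{2Z}.
\]
Since $X\gg Z^4$, we have $Y\geq Z^2$.

Let $\mathcal O$ be the set of Galois orbits $B\subset\cA$ with $|B|\geq R$. Then $|\mathcal O|\ll q/R$. Write $\langle\,\cdot\,\rangle_B$ for the average over $f\in B$. For a function $F$ on $\cA\times\cD$, define the seminorm $\|F\|$ by
\[
\|F\|^2=\frac1{qX}\sum_{B\in\mathcal O}|B|\sum_{d\in\cD}\big|\langle F(f,d)\rangle_B\big|^2.
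\]
It does not increase when $F$ is multiplied by a function of $d$ bounded by $1$. By Cauchy's inequality,
\begin{equation}\label{trivial-norm}
\|F\|^2\leq\frac1{qX}\sum_{f\in\cA}\sum_{d\in\cD}|F(f,d)|^2.
\end{equation}

\subsection{Short sums}
We first show that Hecke eigenvalues cancel over every large set of forms. The device of raising a short sum to a high power before applying the large sieve is due to Linnik; compare \cite{DK}.

\begin{lemma}\label{lemma-bias}
Let $B\subset\cA$ with $|B|\geq q^{1/3}$. For $1\leq T\leq q$,
\[
\sum_{n\leq T}\big|\langle\lambda_f(n)\rangle_B\big|\ll q^\ve T^{11/12}.
\]
\end{lemma}

\begin{proof}
If $T\leq q^\ve$, this follows from Deligne's bound. Otherwise $r=\lceil\log q/\log T\rceil$ is bounded in terms of $\ve$, and $q\leq T^r\leq q^2$.

The sum equals $\langle P(f)\rangle_B$, where $P(f)=\sum_{n\leq T}a_n\lambda_f(n)$ for suitable signs $a_n$. By \eqref{hecke}, a product $\lambda_f(n_1)\cdots\lambda_f(n_r)$ is a sum of at most $\tau(n_1)\cdots\tau(n_r)$ terms $\lambda_f(n_1\cdots n_r/e^2)$. Hence
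\[
P(f)^r=\sum_{m\leq T^r}c_m\lambda_f(m),\qquad c_m\ll q^\ve(T^r/m)^{1/2},
\]
with $c_m$ independent of $f$. By \eqref{sieve-f}, $\sum_{f\in\cA}|P(f)|^{2r}\ll q^\ve T^{2r}$. H\"older's inequality now gives
\[
\langle|P(f)|\rangle_B\ll q^\ve T|B|^{-1/(2r)}\leq q^\ve Tq^{-1/(6r)}\leq q^\ve T^{11/12}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lemma-short}
Let $1\leq T\leq X$, and let $\alpha(n,d)$ be supported on $T<n\leq\min(2T,X)$. Then
\[
\Big\|\sum_n\alpha(n,d)\frac{\lambda_f(n)\chi_d(n)}{\sqrt n}\Big\|\ll q^\ve[\alpha]\,T^{-1/48}.
\]
\end{lemma}

\begin{proof}
By Section \ref{subsec-split} we may assume that $\alpha=\alpha(n)$ and $|\alpha|\leq1$. Write $n=am^2$ with $a$ square-free, and put $H=T^{1/24}$.

There are $O(T/H)$ integers $n\leq2T$ with $m>H$. By \eqref{trivial-norm} and \eqref{sieve-f}, applied for each $d$, their contribution has squared seminorm $O(q^\ve/H)$.

For the terms with $m\leq H$, fix $B\in\mathcal O$ and put $b(n)=\alpha(n)n^{-1/2}\langle\lambda_f(n)\rangle_B$. Lemma \ref{lemma-bias} and Deligne's bound give $\sum_n|b(n)|^2\ll q^\ve T^{-1/12}$. Each square class contains at most $H$ of the integers in question. So \eqref{sieve-d} gives
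\[
\frac1X\sum_{d\in\cD}\Big|\sum_{n:\,m\leq H}b(n)\chi_d(n)\Big|^2\ll q^\ve H\sum_n|b(n)|^2\ll q^\ve T^{-1/24}.
\]
We multiply by $|B|/q$ and sum over $B$.
\end{proof}

\subsection{Long sums}
Both inequalities in \eqref{window} enter in the next lemma.

\begin{lemma}\label{lemma-long}
For any complex numbers $w_f$ with $|w_f|\leq1$,
\[
\|w_fS^\sharp(f,d)\|\ll q^\ve Z^{-3/4}.
\]
\end{lemma}

\begin{proof}
For $g,g'\in\mathcal B$, let $C(g,g')=\sum_{d\in\cD}S^\sharp(g,d)\overline{S^\sharp(g',d)}$. Expanding the square and applying Cauchy's inequality, we have
\[
\|w_fS^\sharp\|^2\leq\frac1{qX}\sum_{B\in\mathcal O}\frac1{|B|}\sum_{f,f'\in B}|C(f,f')|
\leq\frac{|\mathcal O|^{1/2}}{qX}\Big(\sum_{f,f'\in\cA}|C(f,f')|^2\Big)^{1/2}.
\]
The last sum no longer involves the orbits. We insert the weights $\omega_f\gg q^{-1-\ve}$, extend the sum to $\mathcal B$ by positivity, and interchange the order of summation:
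\[
\sum_{f,f'\in\cA}|C(f,f')|^2\ll q^{2+\ve}\sum_{g,g'\in\mathcal B}\omega_g\omega_{g'}|C(g,g')|^2
=q^{2+\ve}\sum_{d_1,d_2\in\cD}|G(d_1,d_2)|^2.
\]
By Proposition \ref{prop-gram},
\[
\|w_fS^\sharp\|^4\ll q^\ve\Big(\frac{qZ}{RX}+\frac{X^2}{qR}+\frac{q^{1/5}}{R}\Big).
\]
By \eqref{window} and \eqref{sizes}, each of the three terms is at most $Zq^{-\eta}=Z^{-3}$.
\end{proof}

\subsection{The mollifier}
We need a mollifier which removes all the terms $1<n\leq Z$ once the Hecke relations have been applied. Let $\psi_d$ be the principal character modulo $q|d|$. On functions $y$ on the positive integers $a\leq Z$, define
\[
(K_dy)(a)=\sum_{r\mid a}\Lambda(r)y(a/r)+\sum_{r\leq Z/a}\frac{\psi_d(r)\Lambda(r)}{r}y(ar).
\]
Now let $y$ depend also on $d$. By Section \ref{subsec-split}, applying $\kappa_dK_d$ multiplies $[y]$ by at most
\[
\max_{d\in\cD}\frac{2\log Z+O(1)}{\mathcal L_d}\leq\frac{\eta/2}{1/2+\eta}+o(1)\leq\frac12.
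\]
Hence the series $y_d=\sum_{i\geq0}(\kappa_dK_d)^i\mu$ converges, and
\begin{equation}\label{y-equation}
y_d(a)-\kappa_d(K_dy_d)(a)=\mu(a)\quad(a\leq Z),\qquad [y]\leq2.
\end{equation}
For $j=0$ this simply says that $y_d=\mu$. We take
\[
\cM(f,d)=\sum_{m\leq Z}x_d(m)\frac{\lambda_f(m)\chi_d(m)}{\sqrt m},\qquad
x_d(m)=\sum_{e\leq Z/m}\frac{\mu(e)\psi_d(e)}{e}y_d(me).
\]
Then $[x]\ll\log q$. Since $\psi_d$ is completely multiplicative, the identities $\mu*1=\mathbf 1_{n=1}$ and $\mu*\log=\Lambda$ give
\begin{equation}\label{inversion}
\begin{aligned}
\sum_{e\leq Z/a}\frac{\psi_d(e)}{e}x_d(ae)&=y_d(a),\\
\sum_{e\leq Z/a}\frac{\psi_d(e)\log e}{e}x_d(ae)&=\sum_{r\leq Z/a}\frac{\psi_d(r)\Lambda(r)}{r}y_d(ar).
\end{aligned}
\end{equation}

\begin{prop}\label{prop-mollified}
We have $\|\cM S-1\|\ll q^\ve Z^{-1/48}$.
\end{prop}

\begin{proof}
By \eqref{hecke},
\begin{equation}\label{expansion}
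\cM(f,d)S^\flat(f,d)=\sum_n\alpha(n,d)\frac{\lambda_f(n)\chi_d(n)}{\sqrt n},
\end{equation}
where
\[
\alpha(n,d)=\sum_{ab=n}\ \sum_{e\leq Z/a}\frac{\psi_d(e)}{e}x_d(ae)v_d(be)U(be/Y).
\]
These coefficients do not depend on $f$, and they vanish for $n>2YZ=X$. For each $e$, the convolution over $ab=n$ is a bilinear operator of $\ell^\infty$-norm $O(q^\ve)$. Therefore
\[
[\alpha]\ll q^\ve[x][v]\ll q^\ve.
\]

Suppose that $n\leq Z$. Then $be\leq Z^2\leq Y$, so $U(be/Y)=1$. By \eqref{v-bounds},
\[
v_d(be)=1-\kappa_d\log b-\kappa_d\log e+O(Zq^{-1/4}).
\]
Using \eqref{inversion}, the identity $\log=1*\Lambda$ and then \eqref{y-equation}, we find
\begin{align*}
\alpha(n,d)&=\sum_{a\mid n}\big(y_d(a)-\kappa_d(K_dy_d)(a)\big)+O(Zq^{-1/4+\ve})\\
&=\mathbf 1_{n=1}+O(Zq^{-1/4+\ve}).
\end{align*}
As $Z^2\leq q^{1/4}$, the terms $n\leq Z$ in \eqref{expansion} sum to $1+O(q^\ve Z^{-1/2})$. We divide the remaining terms into dyadic ranges and apply Lemma \ref{lemma-short}. This gives
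\[
\|\cM S^\flat-1\|\ll q^\ve Z^{-1/48}.
\]

For the long part we treat each term of $\cM$ separately. Lemma \ref{lemma-long}, with $w_f=\lambda_f(m)/\tau(m)$, gives
\[
\|\cM S^\sharp\|\ll q^\ve Z^{-3/4}\sum_{m\leq Z}\frac{\tau(m)}{\sqrt m}\ll q^\ve Z^{-1/4}.
\]
The proposition now follows from \eqref{split-S}.
\end{proof}

\subsection{The proof of Theorem \ref{thm-main}}
Suppose that $(f,d)$ is exceptional of type $j$ and that $f$ lies in $B\in\mathcal O$. By Lemmas \ref{lemma-galois} and \ref{lemma-afe}, $S(f',d)=0$ for every $f'\in B$. So $\langle\cM S-1\rangle_B=-1$ for this $d$. By Proposition \ref{prop-mollified}, the number of such pairs $(f,d)$ is at most
\[
qX\,\|\cM S-1\|^2\ll q^{1+\ve}XZ^{-1/24}=q^{1-\eta/96+\ve}X.
\]
Adding the cases $j=0$ and $j=1$ proves the theorem.\qed

\section{The degrees of Hecke fields}\label{sec-degree}

It is known from the work of Brumer \cite{Br} that high powers of a prime in the level force the Hecke field to contain a real cyclotomic field. At primes with even exponent we gain a further factor, for most forms, from tame inertia.

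\begin{prop}\label{prop-degree}
Let $\beta>0$. All but $O(q^{1-\beta+\ve})$ forms $f\in\cA(2k,q)$ satisfy
\[
\deg f\gg\rho(q)q^{-\beta-\ve}.
\]
\end{prop}

\subsection{The proof of Proposition \ref{prop-degree}}
Write $\Q(\zeta_n)^+$ for the maximal real subfield of the $n$-th cyclotomic field. We use Brumer's result in the form given by K.~Martin \cite[Proposition 2.1]{Ma1}. If $p$ is odd and $p^3\mid q$, or if $p=2$ and $2^9\mid q$, then every $f\in\cA$ satisfies
\[
\Q(\zeta_{p^{r_p}})^+\subset\Q(f),\qquad r_p=\Big\lceil\frac{v_p(q)-v_p(3)}{2}\Big\rceil-1-v_p(2).
\]
Put $r_p=0$ for the other primes. Let $W=\prod_pp^{r_p}$ and $\Pi=\prod_{p\in E}p$. Then $W\mid q$ and $W\Pi\gg q_*$.

Let $p\in E$ and write $v_p(q)=2m_p$. The local component of $f$ at $p$ is a principal series, a ramified quadratic twist of the Steinberg representation, or a supercuspidal representation attached to the unramified quadratic extension of $\Q_p$ (see \cite[Section 2]{DPT}). Its central character is trivial, so inertia acts on its Langlands parameter through $\theta_p\oplus\theta_p^{-1}$. Here $\theta_p$ is a character of one of the two groups
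\[
(\Z/p^{m_p})^\times,\qquad (\mathfrak o/p^{m_p})^\times/(\Z/p^{m_p})^\times,
\]
where $\mathfrak o$ is the ring of integers of the unramified quadratic extension. These groups are cyclic of order $p^{m_p-1}(p\mp1)$.

Let $t_p$ be the prime-to-$p$ part of the order of $\theta_p$, so that $t_p\mid p^2-1$. The traces of inertia lie in $\Q(f)$, whence $\Q(\zeta_{t_p})^+\subset\Q(f)$; see \cite[Lemmas 3.1 and 3.2]{DPT}.

Put $n=\lcm(W,(t_p)_{p\in E})$, and let $\omega(q)$ be the number of primes dividing $q$. The field $\Q(\zeta_n)$ has degree at most $4^{\omega(q)}$ over the compositum of the real fields above. So $\deg f\gg nq^{-\ve}$. The ratio of the product of several integers to their least common multiple does not increase when each is replaced by a divisor. By \eqref{def-rho},
\[
n\geq\frac{W}{\gamma(q)}\prod_{p\in E}t_p.
\]
This proves the required bound whenever $\prod_{p\in E}t_p\geq\Pi q^{-\beta}$.

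It remains to count the other forms. There are at most $\prod_{p\in E}\tau(p^2-1)\ll q^\ve$ tuples $(t_p)$. Each comes from at most $\prod_{p\in E}2t_pp^{m_p-1}$ tuples $(\theta_p)$. So the number of tuples $(\theta_p)$ with $\prod t_p<\Pi q^{-\beta}$ is
\begin{equation}\label{count-types}
\ll q^{-\beta+\ve}\prod_{p\in E}p^{m_p}.
\end{equation}

Fix such a tuple. For each $p\in E$ there is a representation $\xi_p$ of $GL_2(\Z_p)$, of dimension at most $p^{m_p-1}(p+1)$, which occurs in every local component with inertial character $\theta_p$; see \cite{He,We}. Let $q'$ be the part of $q$ prime to $\Pi$. Let $\xi$ be the tensor product of the $\xi_p$ with the permutation representation on $\mathbb P^1(\Z/q')$.

A newform with the given tuple yields a non-zero holomorphic cusp form of weight $2k$ for $SL_2(\Z)$ with values in $\xi^\vee$. Distinct newforms generate inequivalent automorphic representations, so they yield linearly independent forms. By the Eichler--Shimura embedding, and since $SL_2(\Z)$ has two generators, their number is at most
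\[
\dim H^1\big(SL_2(\Z),\xi^\vee\otimes\mathrm{Sym}^{2k-2}\big)\leq2(2k-1)\dim\xi\ll q^{1+\ve}\prod_{p\in E}p^{-m_p}.
\]
Multiplying by \eqref{count-types} proves the proposition.\qed

\subsection{The proof of Theorem \ref{thm-half}}
Put $R=\rho(q)q^{-\eta/2}$. Then \eqref{window-rho} implies that $R\geq1$ and that \eqref{window} holds with $\eta/2$ in place of $\eta$. By Proposition \ref{prop-degree} with $\beta=\eta/3$, only $O(q^{1-\eta/4})$ forms have degree less than $R$. Theorem \ref{thm-main} therefore shows that the total number of exceptional pairs is $O(q^{1-\eta/200}X)$.

Since $X\geq q^{1/2}$, counting prime discriminants gives $|\cD|\gg Xq^{-\ve}$. By \eqref{dimension}, the proportion of $d\in\cD$ with more than $q^{-\delta}|\cA|$ exceptional forms is
\[
\ll q^{\delta-\eta/200+\ve}\ll q^{-\delta}.
\]
For every $d\in\cD$, \eqref{dimension} also shows that $\frac12|\cA|+O(q^{1/2+\ve})$ of the twists have root number $1$. The other twists have central value zero. This gives the asymptotic formula.

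In case (a) we have $\rho(q)=p$. In case (c) we have $\rho(q)\geq q^{2/5}$. In case (d) we have $\rho(q)=NM^2=q^{1/3}M^{1/3}$. In case (b), Lemma \ref{lemma-gamma} gives $\rho(N^2)=N^{1-o(1)}$ on a set of density one. In each case \eqref{window-rho} holds with a smaller value of $\eta$.\qed

\subsection{The proof of Theorem \ref{thm-bsd}}
Take $d$ for which the conclusion of Theorem \ref{thm-half} holds. The variety $J^{(d)}$ is isogenous to the product of the modular abelian varieties $A_{f\otimes\chi_d}$, with one $f$ from each Galois orbit in $\cA(2,q)$. The factor attached to $f$ has dimension $\deg f$. Let $A$ be the product of the factors for which $(f,d)$ is not exceptional.

For such a factor, every conjugate of $f\otimes\chi_d$ has analytic rank $0$ if the root number is $1$, and analytic rank $1$ otherwise. By Gross--Zagier \cite{GZ} and Kolyvagin--Logachev \cite{KL}, the factor has Mordell--Weil rank $0$ or $\deg f$ respectively, and its Tate--Shafarevich group is finite. Together with \eqref{dimension}, this proves the assertions about $A$.

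There are at most $q^{-\delta}\dim J$ exceptional forms. Each of their twists has analytic rank $O(\log q)$, by Jensen's formula. This gives the analytic rank of $J^{(d)}$.\qed

\appendix
\section{Square levels}\label{appendix}

We show that the factor $\gamma(q)$ in \eqref{def-rho} is negligible for almost all squares.

\begin{lemma}\label{lemma-gamma}
For all but $O(x/\log\log x)$ integers $N\leq x$, one has $\log\gamma(N^2)\leq(\log\log x)^3$.
\end{lemma}

\begin{proof}
The ratio of the product of several integers to their least common multiple divides the product of their pairwise greatest common divisors. Hence
\[
\log\gamma(N^2)\leq\sum_{p\mid N}\log\gcd(p^2-1,N^2)+\sum_{\substack{p<p'\\pp'\mid N}}\log\gcd(p^2-1,p'^2-1).
\]
Let $m=\ell^a$ be a prime power, and let $s(m)$ be the sum of $1/p$ over primes $p\leq x$ with $p^2\equiv1\pmod m$. These primes are congruent to $\pm1$ modulo $m/(m,2)$. The Brun--Titchmarsh inequality gives $s(m)\ll m^{-1}\log\log x$.

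If $m$ divides $\gcd(p^2-1,N^2)$ and $p\mid N$, then $\ell p\mid N$. Therefore
\[
\frac1x\sum_{N\leq x}\log\gamma(N^2)\leq\sum_{m=\ell^a}\Big(\frac{s(m)}{\ell}+s(m)^2\Big)\log\ell\ll(\log\log x)^2.
\]
The lemma follows from Markov's inequality.
\end{proof}

\end{document}
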